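\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Proof}{\noindent{\sc Proof.}\ }
\newcommand{\EndProof}{\hfill$\Box$\medskip}
\newcommand{\Loop}[3]{\mbox{\tt from }#1\mbox{ \tt repeat }#2\mbox{ \tt until }#3}

\title{Piecewise isometries of the plane with intermediate complexity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The number $p(n)$ of itineraries of length $n$ of a planar piecewise isometry is known to be polynomially bounded if the rotations have finite order, and subexponential in general. We show that the fastest possible growth is of stretched-exponential type. We construct an invertible piecewise isometry of a square, defined over $\Q$, for which $p(n)$ exceeds $\exp(n^c)$ for some $c>0$, as does the number of periodic islands of period at most $n$. Superpolynomial growth can be produced from any irrational angle. Conversely, every planar piecewise isometry satisfies $p(n)\leqslant\exp(Cn^{\gamma})$ for some $\gamma<1$, and over a number field any $\gamma>1/2$ will do.

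For the rhombus maps with a Diophantine angle we obtain the much smaller bound $\exp(C\log^2n)$. As an application of the construction, we exhibit a non-convex polyhedral billiard in $\R^3$ with superpolynomially many periodic trajectories.
\end{abstract}

%--------------------------------------------------------------------
\section{Introduction}

A piecewise isometry (PWI) cuts a polygon into finitely many \textit{atoms} and moves each of them rigidly. Nearby orbits separate only when a cut passes between them. The basic measure of the resulting disorder is the \textit{complexity} $p(n)$, the number of sequences of atoms which an orbit can visit in $n$ steps.

For interval-exchange transformations the complexity is at most linear, and an induced map has a bounded number of atoms. This finiteness underlies their renormalization theory, including the theorem of Boshernitzan and Carroll on quadratic fields \cite{BoshernitzanCarroll}.

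Much work in two dimensions has been a search for similar finiteness. Self-similarity was found for rotations of finite order with quadratic trace \cite{AdlerKitchensTresser,KouptsovLowensteinVivaldi}, and renormalization schemes for parametric families were constructed by Hooper \cite{Hooper} and Schwartz \cite{Schwartz}. Lowenstein and Vivaldi \cite{LowensteinVivaldi} renormalized a one-parameter family of maps of a rhombus with rotation angle $\pi/4$, and showed that its self-similar members are those defined over $\Q(\sqrt2)$. In all these systems the rotations generate a finite group, and then $p(n)$ is bounded by a polynomial for elementary reasons (see \cite{Goetz}, and \cite{BedarideCassaigne} for exact computations).

Once an irrational rotation is present, as in the rhombus map with a general angle \cite{Ashwin}, very little is known. The one general result on complexity is that the entropy vanishes: $\log p(n)=o(n)$. It is due to Gutkin and Haydn for polygon exchanges \cite{GutkinHaydn}, and to Buzzi in all dimensions \cite{Buzzi}. To our knowledge no explicit rate was available, and no example with more than polynomial growth. For polygonal billiards, where Katok proved subexponential growth \cite{Katok}, polynomial growth is the subject of a well-known conjecture of his; explicit subexponential bounds for typical triangles were given by Scheglov \cite{Scheglov}.

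We have three main results, stated in section \ref{section:MainResults}. Theorem \ref{thm:Lower} shows that polynomial bounds fail in the plane. Every irrational angle gives rise to an invertible PWI with superpolynomial complexity. If the cosine of the angle is algebraic, the complexity and the number of periodic islands can be made to exceed $\exp(n^c)$. No restriction on the field of definition prevents this, since it happens over $\Q$. Theorem \ref{thm:Upper} gives an upper bound of the same type for every planar PWI. Theorem \ref{thm:Rhombus} shows that the rhombus maps with a Diophantine angle are much tamer.

Let us sketch the mechanism behind theorem \ref{thm:Lower}. Rotate the plane by an irrational angle until a point returns to a fixed wedge. If the point is at distance about $\delta$ from the vertex, the return map is a rotation by an angle of about $\delta$. Finitely many wedges therefore supply small isometries at infinitely many scales, the scale being selected by the point itself. Commutators give translations of size $\delta^2,\delta^3,\ldots$, which let the leading digits of the position serve as counters. The counters direct the point along words of polynomial length in the isometry group, whose total effect is an exponentially small translation. With these translations the orbit reads $N$ digits of its own initial position in time polynomial in $N$. To remain invertible, it writes in one coordinate each digit which it removes from the other.

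Storing data in the digits of two coordinates is familiar from Moore's generalized shifts \cite{Moore}, which however depend on expansion and contraction. We use standard devices of reversible computation, namely Bennett's erasure by running backwards \cite{Bennett} and loops with an entry test \cite{YokoyamaAxelsenGluck}. Continued fractions appear in return maps to a cone in \cite{CockramAshwinRodrigues}. The main external ingredient is a theorem of Hesse, Allender and Barrington on iterated multiplication \cite{HesseAllenderBarrington}, stated in section \ref{section:Expansions}.

\subsection{Structure of the paper}

\noindent\textit{Sections 2, 3: Definitions and statements}\smallskip

We fix the notation and state the three theorems.\medskip

\noindent\textit{Sections 4--7: Tools for the construction}\smallskip

Section \ref{section:Routines} explains how partially defined PWIs are assembled. In section \ref{section:Wedge} we prove the Wedge Lemma, and in section \ref{section:Counters} we build the counters. Section \ref{section:Expansions} provides short expansions of very small numbers.\medskip

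\noindent\textit{Sections 8--10: Proofs of the theorems}\smallskip

The upper bounds, in sections \ref{section:ProofUpper} and \ref{section:ProofRhombus}, can be read directly after section \ref{section:MainResults}.\medskip

\noindent\textit{Section 11: Polyhedral billiards}\smallskip

We realize an arbitrary invertible PWI by flat mirrors in $\R^3$.

%--------------------------------------------------------------------
\section{Definitions and notation}\label{section:Definitions}

We identify the plane with $\C$. The letters $c$ and $C$ denote positive constants, which may depend on the map under consideration and may change from line to line.

\subsection{Piecewise isometries}

A \textit{polygon} is a bounded open set whose boundary consists of finitely many segments; it need not be convex or connected. A PWI $T$ of a polygon $\Omega$ is given by finitely many disjoint polygons $P_a\subset\Omega$, the atoms, which fill $\Omega$ up to a set of zero measure, and by isometries
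$$
g_a(z)=\zeta_az+\tau_a,\qquad |\zeta_a|=1,\qquad g_a(P_a)\subset\overline\Omega .
$$
We put $T=g_a$ on $P_a$, and leave $T$ undefined elsewhere. The PWI is \textit{invertible} if the sets $g_a(P_a)$ are disjoint. It is \textit{defined over} a field $F\subset\R$ if all vertices and all $\zeta_a,\tau_a$ lie in $F+iF$. Its \textit{rank} is the torsion-free rank of the multiplicative group generated by the $\zeta_a$.

An angle $\theta$ is \textit{irrational} if $\theta/\pi\notin\Q$, and \textit{Diophantine} if $|e^{ik\theta}-1|\geqslant ck^{-C}$ for all $k\geqslant1$. Almost every angle is Diophantine. By Baker's theorem on linear forms in logarithms \cite[theorem 3.1]{Baker}, so is every irrational angle with algebraic cosine.

\subsection{Complexity and islands}

An \textit{$n$-cell} is a non-empty set of the form
$$
P_{a_0}\cap T^{-1}P_{a_1}\cap\cdots\cap T^{-(n-1)}P_{a_{n-1}} .
$$
It is open, and $T^n$ acts on it as a single isometry. The complexity $p(n)$ is the number of $n$-cells. It is non-decreasing in $n$.

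A point is \textit{elliptic} with period $k$ if it lies in a $k$-cell on which $T^k$ is a non-trivial rotation about that point. It is then the centre of a disc of points with the same periodic itinerary, an island. Let $\nu(n)$ be the number of points which are elliptic with some period $k\leqslant n$. A non-trivial rotation has only one fixed point, and so
\begin{equation}\label{eq:nu}
\nu(n)\leqslant p(1)+\cdots+p(n)\leqslant n\,p(n).
\end{equation}

%--------------------------------------------------------------------
\section{Main results}\label{section:MainResults}

\begin{theorem}\label{thm:Lower}
Let $\theta$ be an irrational angle. There is an invertible PWI of a square, defined over $\Q(\cos\theta,\sin\theta)$ and with rotation angles in $\{0,\pi,\theta,-\theta\}$, with the following properties.

\noindent$i)$ We have $\nu(n)\geqslant\exp(c\log^2n)$ for infinitely many $n$.

\noindent$ii)$ If $\cos\theta$ is algebraic, then $\nu(n)\geqslant\exp(n^c)$ for all sufficiently large $n$.
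\end{theorem}

By (\ref{eq:nu}) the same bounds hold for $p(n)$, with a smaller $c$. The choice $e^{i\theta}=(3+4i)/5$ gives an example defined over $\Q$.

\begin{theorem}\label{thm:Upper}
Let $T$ be a PWI of rank $r$, not necessarily invertible, and let $n\geqslant2$.

\noindent$i)$ If $r=0$, then $p(n)\leqslant n^C$.

\noindent$ii)$ If $r\geqslant1$, then $\log p(n)\leqslant Cn^{r/(r+1)}\log^2n$.

\noindent$iii)$ If $T$ is defined over a number field, then $\log p(n)\leqslant Cn^{1/2}\log n$.
\end{theorem}

Statement $i)$ is classical, and is included for comparison. Together with theorem \ref{thm:Lower} it gives a dichotomy. Let $G$ be a group of rotations containing the half-turn. All PWIs with rotational components in $G$ have polynomially bounded complexity if and only if every element of $G$ has finite order.

\begin{theorem}\label{thm:Rhombus}
Let $T$ be an invertible PWI which rotates every atom by the same Diophantine angle $\theta$. Suppose that the angle between any two edges of atoms belongs to $\theta\Z+\pi\Z$. Then $p(n)\leqslant\exp(C\log^2n)$ for $n\geqslant2$.
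\end{theorem}

This applies, for every real parameter $t$, to the map
$$
(x,y)\mapsto(2x\cos\theta-y+t,\;x)\pmod 1
$$
of the unit square, which a linear change of coordinates turns into a PWI of a rhombus. These are the rhombus maps of \cite{LowensteinVivaldi}, with $\pi/4$ replaced by $\theta$.

\begin{corollary}\label{cor:Billiard}
There is a billiard table in $\R^3$, consisting of a cube with finitely many disjoint polyhedral obstacles removed, with the following property. For all large $n$, the periodic trajectories with at most $n$ reflections follow at least $\exp(n^c)$ distinct sequences of faces.
\end{corollary}

The exponents in theorems \ref{thm:Lower} and \ref{thm:Upper} do not match: our construction gives a small value of $c$, which we have not tried to optimize. We also do not know whether the bound of theorem \ref{thm:Rhombus} can be replaced by a polynomial.

%--------------------------------------------------------------------
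\section{Routines}\label{section:Routines}

From here to the end of section \ref{section:ProofLower} we fix an irrational angle $\theta$, and put
$$
\zeta=e^{i\theta},\qquad K=\Q(i,\zeta).
$$
Then $K=F+iF$, with $F=\Q(\cos\theta,\sin\theta)$.

A \textit{sheet} is a copy of $\C$. A \textit{routine} consists of finitely many sheets and an injective, partially defined map of their disjoint union. The domain of the map is a finite disjoint union of open polygonal regions, possibly unbounded, whose edges lie on lines defined over $F$. Each region is sent to some sheet by an isometry
\begin{equation}\label{eq:Elementary}
z\mapsto\zeta^kz+\tau,\qquad k\in\{0,1,-1\},\quad\tau\in K .
\end{equation}

A routine acts on \textit{states}, a state being a point of $\C$ together with the values of finitely many bits. For each value of the bits there is one \textit{entrance} sheet and one \textit{exit} sheet. Nothing is mapped into an entrance sheet, and the map is undefined on the exit sheets. The routine sends the state $S$ to the state $S'$ in $n$ steps if the orbit starting at the entrance copy of $S$ reaches the exit copy of $S'$ at time $n$. Since the regions are open, all nearby states then follow the same path.

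By taking copies of a routine we may add bits which it ignores. A \textit{scratch bit} is one which is $0$ at entrance and at exit. We omit it from the state, no longer regarding the sheets where it equals $1$ as entrances or exits. A \textit{test} is a routine which flips a designated bit if a certain condition holds, and has no other effect.

We shall use four constructions. Each occurrence of a routine inside a larger one is a separate copy.

\begin{itemize}
\item[(R1)] \textit{Elementary routines.} Apply an isometry (\ref{eq:Elementary}). Test whether $z$ lies in a given triangle or half-plane, this being undefined on the boundary. Test a Boolean condition on the other bits.

\item[(R2)] \textit{Composition and inversion.} Map the exits of one routine identically to the entrances of another. Reverse all arrows of a routine, exchanging entrances and exits.

\item[(R3)] \textit{Conditional.} If $A$ does not involve the bit $\beta$, pass through $A$ when $\beta=1$, and go directly to the exit when $\beta=0$.

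\item[(R4)] \textit{Loop.} Given a routine $A$ and tests $t_0,t_1$, we form
$$
\Loop{t_0}{A}{t_1}
$$
as follows. Let both tests flip a new bit $\beta$. The entrance of the loop leads to the entrance of $t_0$ with $\beta=1$, and the exit of $A$ leads to the entrance of $t_0$ with $\beta=0$. The test $t_0$ is followed by $t_1$. The exit of $t_1$ leads to the exit of the loop if $\beta=1$, and to the entrance of $A$ if $\beta=0$.
\end{itemize}

In (R2)--(R4) no sheet receives two of the new connections, so injectivity is preserved. Consider states $S_0,\ldots,S_l$, with $l\geqslant0$, such that $A$ sends each to the next. Suppose that among them $t_0$ holds only at $S_0$, and $t_1$ only at $S_l$. Then $\beta=0$ after each passage through $t_0$, and the loop sends $S_0$ to $S_l$. Loops will only be used in this situation.

A Boolean combination of tests is a test: record the outcomes in scratch bits, combine them by (R1), and repeat the tests to clear the scratch bits.

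%--------------------------------------------------------------------
\section{The wedge}\label{section:Wedge}

\subsection{Good scales}

Let $Q_j$ be the denominators of the convergents of $\theta/2\pi$, and let $\delta_j$ be the distance from $Q_j\theta$ to $2\pi\Z$. We recall that $Q_{j+1}\delta_j<2\pi$, that $\delta_{j-1}\geqslant\delta_j+\delta_{j+1}$, and that
\begin{equation}\label{eq:Best}
\operatorname{dist}(k\theta,2\pi\Z)\geqslant\delta_{j-1}\qquad(0<k<Q_j).
\end{equation}
We call $\delta=\delta_j$ a \textit{good scale} if $\delta_{j-1}\geqslant\frac32\delta_j$. If $\delta_{j+1}$ is not good, then $\delta_{j+1}>\frac23\delta_j$, and so $\delta_j$ is good. Thus one of any two consecutive scales is good. If $\theta$ is Diophantine, then $\delta_{j+1}\geqslant cQ_{j+1}^{-C}\geqslant c\,\delta_j^C$. In this case consecutive small good scales $\delta>\delta'$ satisfy
\begin{equation}\label{eq:Dense}
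\delta'\geqslant\delta^C .
\end{equation}

The \textit{sign} of $\delta=\delta_j$ is the number $\epsilon=\pm1$ for which $\zeta^{\epsilon Q_j}=e^{i\delta}$. We fix a sign, and let $\delta$ range over the sufficiently small good scales of that sign. \textit{All our routines will be independent of $\delta$.}

Let $w,w'\in K$, and let $g_\delta$ be isometries with $g_\delta(\delta w)=\delta(w'+o(1))$ as $\delta\to0$. We say that $g_\delta$ is \textit{available from $w$ to $w'$} if there are a routine and a constant $\kappa>0$ such that, for all small $\delta$, the routine performs $g_\delta$ on the disc $|z-\delta w|<\kappa\delta$ in $O(1/\delta)$ steps, along uniformly bounded orbits. Availability is preserved by composition and inversion, at the cost of reducing $\kappa$.

\subsection{The Wedge Lemma}

We put
$$
s=\sin\delta,\qquad\sigma=i(1-e^{i\delta}).
$$
Then $\sigma=\delta+O(\delta^2)$, $\re\sigma=s$, and $e^{-i\delta}\sigma=\bar\sigma$.
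\medskip

\noindent{\bf Wedge Lemma.}
{\sl Let $w,w'\in K$ be linearly independent over $\R$, and let $v=w'-w$. Then both isometries
$$
g^+_v(z)=e^{i\delta}z+\sigma v,\qquad g^-_v(z)=e^{-i\delta}z+\bar\sigma v
$$
are available from $w$ to $w'$.}
\medskip

\Proof
Since $g_v^-$ is the inverse of $g^+_{-v}$, it suffices to treat $g_v^+$. Let $R$ be the rotation by $\epsilon\theta$ about the point $iv$. If $\delta=\delta_j$ and $Q=Q_j$, then $R^Q=g^+_v$.

The linear form $\ell(z)=\re(\overline{iv}\,z)$ takes a constant non-zero value on the segment
$$
I=[\,w-v/4,\;w'+v/4\,].
$$
Hence $|\ell(z)|\geqslant c|z|$ on the cone over $I$. Let $W$ be the open triangle with vertex $0$ and opposite side $\lambda I$, where the rational number $\lambda>0$ is so small that $|z|^2\leqslant|\ell(z)|$ on $\overline W$.

Let $|z-\delta w|<\kappa\delta$. For small $\kappa$ and $\delta$, both $z$ and $R^Qz$ lie in $W$. We claim that $R^kz\notin\overline W$ for $0<k<Q$. Suppose that $z'=R^kz\in\overline W$. The equality $|z'-iv|=|z-iv|$ reads
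$$
\ell(z')-\tfrac12|z'|^2=\ell(z)-\tfrac12|z|^2 .
$$
The left side has modulus at least $\frac12|\ell(z')|$, so $|z'|=O(\delta)$. Therefore $\ell(z')=\delta\ell(w)+O(\kappa\delta+\delta^2)$, and $z'$ is within $O(\kappa\delta+\delta^2)$ of the segment $\delta I$. It follows that
$$
|z'-z|\leqslant\left(\tfrac54+O(\kappa+\delta)\right)\delta|v| .
$$
On the other hand, (\ref{eq:Best}) gives
$$
|z'-z|=|\zeta^k-1|\,|z-iv|\geqslant\left(\tfrac32-O(\delta)\right)\delta|v| .
$$
For small $\kappa$ and $\delta$ this is a contradiction, which proves the claim.

The required routine applies $R$ once, and then runs
$$
\Loop{z\in R(W)}{R}{z\in W}.
$$
It takes $O(Q)=O(1/\delta)$ steps, and the orbit stays on a circle about $iv$.
\EndProof

\subsection{The magnified plane}

We introduce a local coordinate $\xi$ by
\begin{equation}\label{eq:xi}
z=s(1+\xi).
\end{equation}

\begin{proposition}\label{prop:Magnified}
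Fix $v\in K$, $e\in K\setminus\{0\}$ and an integer $m\geqslant1$. Each of the operations
$$
\xi\mapsto\xi+s^mv,\qquad\xi\mapsto\zeta\xi,\qquad\mbox{test whether }\re(\bar e\xi)>0
$$
is performed exactly by a routine, in $O(1/\delta)$ steps, for all $\xi$ in a fixed neighbourhood of $0$. (For the test we assume $\re(\bar e\xi)\neq0$.)
\end{proposition}

\Proof
We first work with the coordinate $z$. Applying $g_u^+$ and then $g_u^-$ gives the translation by $2\bar\sigma u$; the opposite order gives the translation by $2\sigma u$. Let $w,w'\in K$ be independent, and divide the segment between them into four equal parts. Using both orders, with $u=(w'-w)/4$, we find that the translation by $s(w'-w)$ is available from $w$ to $w'$. By passing through an intermediate point, the same holds for any non-zero $w,w'\in K$.

Applying $g^+_{w'-w}$ and returning by the translation by $\sigma(w-w')$, we find that the rotation $z\mapsto e^{i\delta}z$ is available from $w$ to $w$, for any $w\neq0$. Conjugating by this rotation and by its inverse, we turn translations by $\tau$ and $-\tau$ into translations by $e^{i\delta}\tau$ and $-e^{-i\delta}\tau$. Their composition is the translation by $2is\tau$. Taking $\tau=s^mv/2i$, we see by induction on $m\geqslant1$ that the translation by $s^{m+1}v$ is available from $1$ to $1$. (For $m=1$ we pass through the point $1+v/2i$, which must not be $0$; if it is, we use $v/2$ twice.) This is the first operation.

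For the second, multiply $z$ by $\zeta$, and then translate by $s(1-\zeta)$. For the third, translate by $s(ie-1)$. Now $z=s(ie+\xi)$ and $\re(\bar ez)=s\re(\bar e\xi)$. Apply the elementary test for the half-plane $\re(\bar ez)>0$, and translate back.
\EndProof

By translating before and after a test, we can also compare $\re(\bar e\xi)$ with any fixed multiple $as^m$, $a\in F$.

%--------------------------------------------------------------------
\section{Counters}\label{section:Counters}

\subsection{The Transfer Lemma}

The following procedure moves a string of digits from one axis to another. We shall use it twice, on very different scales.
\medskip

\noindent{\bf Transfer Lemma.}
{\sl Let $e,f\in K$ be linearly independent over $\R$, and write points of the plane as $xe+yf$. Let $b\geqslant1$ and $0<\alpha\leqslant1/(10b)$. Let $d_1,\ldots,d_J$ be integers in $[0,b]$, and let both coordinates of the point $\omega$ have modulus less than $\alpha^J/4$. Then the loops
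\begin{equation}\label{eq:Transfer}
\Loop{y<\tfrac12\alpha^{J+1-j}}{\bigl(\mbox{\rm add }\alpha^{J+1-j}f-\alpha^je\bigr)}{x<\tfrac12\alpha^j},
\end{equation}
performed for $j=1,\ldots,J$, have the effect
$$
e\sum_{j=1}^Jd_j\alpha^j+\omega\;\longmapsto\;f\sum_{j=1}^Jd_j\alpha^{J+1-j}+\omega .
$$
The $j$th loop makes $d_j$ repetitions, and no test meets a case of equality.}
\medskip

\Proof
We have $\sum_{k>j}b\alpha^k\leqslant\alpha^j/9$. By induction on $j$, after $t$ repetitions of the $j$th loop the numbers $x/\alpha^j$ and $y/\alpha^{J+1-j}$ differ from $d_j-t$ and $t$, respectively, by less than $\frac19+\frac14<\frac12$. So for $0\leqslant t\leqslant d_j$ the first test holds only at $t=0$, and the second only at $t=d_j$.
\EndProof

We define the \textit{twist} to be the transfer with $(e,f)=(1,i)$, followed by the transfer with $(e,f)=(i,\zeta^{-1})$, followed by multiplication by $\zeta$. The order of the digits is reversed twice. Hence, for $|\omega|<c\,\alpha^J$, the twist acts as
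\begin{equation}\label{eq:Twist}
\sum_{j=1}^Jd_j\alpha^j+\omega\;\longmapsto\;\sum_{j=1}^Jd_j\alpha^j+\zeta\omega .
\end{equation}

\subsection{Programs}

We consider a machine whose state consists of non-negative integer \textit{counters} $c_1,\ldots,c_\mu$, one complex number $\eta$, and finitely many bits. Its \textit{instructions} are the operations
$$
c_m\mapsto c_m\pm1,\qquad\eta\mapsto\eta+v,\qquad\eta\mapsto\zeta^{\pm1}\eta,
$$
and the tests of $c_m=0$, of $\re(\bar e\eta)>0$, and of Boolean conditions on the bits. Here $v,e\in K$. A \textit{program} is built from finitely many instructions by (R2)--(R4).

Let $B=\lfloor s^{-1/2}\rfloor$. A run of a program is \textit{legal} if the counters stay in $[0,B]$, if $|\eta|\leqslant B$ throughout, and if $\re(\bar e\eta)$ is never zero when its sign is tested.

\begin{proposition}\label{prop:Machine}
Represent the state of the machine by the point
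\begin{equation}\label{eq:Code}
\xi=\sum_{m=1}^{\mu}c_ms^m+s^{\mu+1}\eta .
\end{equation}
For every program there is a routine which, for all small $\delta$, reproduces every legal run, using $O(\delta^{-2})$ steps per instruction.
\end{proposition}

\Proof
It suffices to treat the instructions. Changing a counter, or adding $v$ to $\eta$, is a translation provided by proposition \ref{prop:Magnified}.

For the other instructions we apply the Transfer Lemma to $\xi$, with $\alpha=s$, $J=\mu$, $b=B$ and $\omega=s^{\mu+1}\eta$. Its hypotheses hold because $Bs\to0$. Since $\mu$ is fixed, and $\xi=O(Bs)$ throughout, proposition \ref{prop:Magnified} makes each transfer a routine. It takes $O(B/\delta)$ steps.

By (\ref{eq:Twist}), the twist multiplies $\eta$ by $\zeta$ and preserves the counters. To test $c_m=0$, run the first $m-1$ loops of the transfer for the pair $(1,i)$, test whether $\re\xi<s^m/2$, and run those loops backwards. To test $\re(\bar e\eta)>0$, apply the transfer for the pair $(1,ie)$; if $ie$ is real, do nothing instead. Now $\re(\bar e\xi)=s^{\mu+1}\re(\bar e\eta)$. Test the sign of this quantity, and undo the transfer.
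\EndProof

\subsection{Counting terms}

A \textit{counting term} is an expression built from $0$, $1$ and variables, which range over the non-negative integers, by finitely many of the operations
$$
f+g,\qquad fg,\qquad[f<g],\qquad\sum_{0\leqslant k<g}f .
$$
Here $[f<g]$ is $1$ if $f<g$ and $0$ otherwise, and the variable $k$ does not occur in $g$. Counting terms are closed under substitution, and each is bounded by a polynomial in its variables. We regard the variables as counters.

\begin{lemma}\label{lemma:Repeat}
Let $f$ be a counting term, and let $A$ be a program whose net effect leaves the variables of $f$ unchanged. There is a program $A^f$ which performs $A$ exactly $f$ times. It uses new counters, which begin and end at $0$. Their values, and the number of instructions executed outside $A$, are bounded by a polynomial in the variables of $f$.
\end{lemma}

\Proof
We use induction on $f$. The constants are trivial, $A^{f+g}$ is $A^f$ followed by $A^g$, and $A^{fg}=(A^f)^g$.

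Let $f$ be a variable $a$, and let $k$ be a new counter. If $A$ does not involve $a$, we run
$$
\Loop{k=0}{(A;\ a\mapsto a-1;\ k\mapsto k+1)}{a=0},
$$
and then the inverse of the same loop with $A$ omitted. Taking for $A$ the increment of a new counter $a'$, we obtain a program which copies $a$ to $a'$. For a general $A$ we make this copy, run $A^{a'}$, and undo the copy.

For the term $\sum_{k<g}f$, take a new counter $k$. Repeat $(A^f;\ k\mapsto k+1)$ exactly $g$ times, and then decrease $k$ exactly $g$ times.

For $[f<g]$ we first construct a test. Load $f$ and $g$ into new counters $a,a'$ by repeated increments. Then use a loop, with entry test $k=0$, to decrease $a$ and $a'$ and increase a new counter $k$, until $a=0$ or $a'=0$. Flip a bit if $a'\neq0$, and undo the loop and the loading. Now the required program runs this test, performs $A$ if the bit is set, and runs the test again to clear the bit.

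The polynomial bounds are preserved at each step.
\EndProof

%--------------------------------------------------------------------
\section{Short expansions}\label{section:Expansions}

The counters are too small to hold integers with many digits. Nevertheless they can compute any single digit of such an integer. We recall the result which makes this possible.

A formula of the logic FOM refers to a string of input bits, and its variables range over the positions in the string. It is built from the input bits and the relations $x<y$, $x+y=z$, $xy=z$ by means of Boolean connectives, the quantifiers $\exists$ and $\forall$, and the quantifier `for more than half of the positions'. The relation `the $k$th binary digit of $x$ is $1$' is expressible in this way \cite[theorem 1.17]{Immerman}.
\medskip

\noindent{\bf Theorem} (\cite{BarringtonImmermanStraubing} for sums, \cite{HesseAllenderBarrington} for products and quotients){\bf .}
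{\sl The binary digits of the sum and of the product of $n$ integers of $n$ bits each, and those of the integer part of the quotient of two $n$-bit integers, are given by FOM formulae which do not depend on $n$.}
\medskip

We call an integer-valued function \textit{explicit} if it is built from counting terms by finitely many additions, subtractions, multiplications, integer parts of quotients, and sums or products over $0\leqslant k<g$, where $g$ is a counting term.

\begin{lemma}\label{lemma:Explicit}
If $E$ is explicit, then $\min(\max(E,0),N)$ is given by a counting term in $N$ and the variables of $E$.
\end{lemma}

\Proof
Suppose that the length and the bits of an input string are given by counting terms. Then so is the truth value of any FOM formula. Indeed negation is $[f<1]$, conjunction is a product, and each quantifier is a comparison involving a sum.

Each subexpression of $E$ has polynomially many digits, because the depth of nesting is fixed. By the theorem and induction on the expression, its sign and its $k$th digit are given by counting terms. (Signs are handled by comparisons and by the parity of a count.) Hence $[k<E]$ is a counting term, and so is $\sum_{k<N}[k<E]$.
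\EndProof

We now write very small real numbers as short sums of powers of $\zeta$.

\begin{proposition}\label{prop:Expansions}
In each of the two cases
\begin{itemize}
\item[(a)] $\theta$ is any irrational angle, $b=N$ and $J=\lfloor\log_2N\rfloor$;
\item[(b)] $\zeta$ is moreover algebraic, $b=1$ and $J=N$,
\end{itemize}
there are counting terms $a^\pm(j,k,q,N)\leqslant N^2$ with the following property. For every large $N$ there is a positive integer $q\leqslant N$ such that the number $\alpha=2-\zeta^q-\zeta^{-q}$ satisfies $0<\alpha\leqslant1/(10b)$, and
\begin{equation}\label{eq:Expansion}
\alpha^j=\sum_{k=0}^{2N^2}\bigl(a^+(j,k,q,N)-a^-(j,k,q,N)\bigr)\,\zeta^{k-N^2}\qquad(1\leqslant j\leqslant J).
\end{equation}
\end{proposition}

\Proof
Put $H(x)=2-x^q-x^{-q}$. Then $\alpha=H(\zeta)=|\zeta^q-1|^2$, which is positive because $\theta$ is irrational. By lemma \ref{lemma:Explicit} it suffices to find integer Laurent polynomials $E_j$ with $E_j(\zeta)=\alpha^j$, whose coefficients are explicit functions, and whose exponents and coefficients have modulus at most $N^2$.

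In case (a), Dirichlet's theorem gives $q\leqslant N$ with $|\zeta^q-1|\leqslant2\pi/N$, so that $\alpha\leqslant40/N^2$. We take $E_j=H^j$. The coefficient of $x^{lq}$ is $(-1)^l\binom{2j}{j+l}$ for $|l|\leqslant j$, and the other coefficients vanish. They are explicit, and bounded by $4^J\leqslant N^2$. The exponents are bounded by $qJ\leqslant N^2$.

In case (b) the coefficients of $H^j$ are too large, and we reduce them using the minimal polynomial $\Phi\in\Z[x]$ of $\zeta$. By simultaneous approximation we fix $q$, independently of $N$, so that $H<1/10$ at every root of $\Phi$ on the unit circle. Let
$$
D(x)=\Phi(x)\Phi(x^{-1}),
$$
and let $M$ be an integer with $0\leqslant D\leqslant M$ on the unit circle. There we have $0\leqslant H\leqslant4$, and $D$ is bounded away from zero on the compact set where $H\geqslant1$. So there is an integer $L\geqslant1$ with
\begin{equation}\label{eq:Damping}
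0\leqslant H\,(1-D/M)^L\leqslant1\qquad\mbox{on the unit circle}.
\end{equation}
Define
$$
Y_j=\frac{H^j}{M}\sum_{l=0}^{Lj-1}\Bigl(1-\frac DM\Bigr)^l,\qquad E_j=H^j-D\,\lfloor Y_j\rfloor,
$$
where the integer part is taken coefficient by coefficient. Then $E_j$ has integer coefficients, its exponents are $O(j)$, and $E_j(\zeta)=\alpha^j$ because $D(\zeta)=0$. Summing the geometric progression, we find
$$
E_j=\bigl(H(1-D/M)^L\bigr)^j+D\,\bigl(Y_j-\lfloor Y_j\rfloor\bigr).
$$
By (\ref{eq:Damping}) the coefficients of the first summand have modulus at most $1$. Those of the second are bounded by the sum of the moduli of the coefficients of $D$. Thus the coefficients of $E_j$ are bounded independently of $j$.

Finally, $H$ and $M-D$ are fixed integer Laurent polynomials. By the multinomial formula the coefficients of their powers are explicit. Hence so are those of
$$
M^{Lj}Y_j=H^j\sum_{l=0}^{Lj-1}M^{Lj-1-l}(M-D)^l,
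$$
of $\lfloor Y_j\rfloor$, and of $E_j$.
\EndProof

%--------------------------------------------------------------------
\section{Proof of Theorem 1}\label{section:ProofLower}

We use case (b) of proposition \ref{prop:Expansions} if $\cos\theta$ is algebraic, and case (a) otherwise. The numbers $N$, $q$ and $J$ are stored in counters, so that the program below does not depend on them.

\subsection{The program}

Fix $v\in K$, and suppose that a counter holds a value $j\in[1,J]$. By lemma \ref{lemma:Repeat}, the following is a program:
\begin{enumerate}
\item multiply $\eta$ by $\zeta$, $N^2$ times;
\item for $k=0,\ldots,2N^2$, add $v$ to $\eta$ exactly $a^+(j,k,q,N)$ times, subtract it $a^-(j,k,q,N)$ times, and multiply $\eta$ by $\zeta^{-1}$;
\item return $k$ to $0$, and multiply $\eta$ by $\zeta$, $N^2+1$ times.
\end{enumerate}
The rotations cancel, and the quantity added at stage $k$ is subsequently multiplied by $\zeta^{k-N^2}$. By (\ref{eq:Expansion}), the net effect is
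$$
\eta\mapsto\eta+\alpha^jv .
$$

With these translations and the sign tests we can apply the loop (\ref{eq:Transfer}) to $\eta$, keeping $j$ and $J+1-j$ in two counters. By lemma \ref{lemma:Repeat} we can do so for $j=1,\ldots,J$, and then clear these counters. Hence a single program performs the twist (\ref{eq:Twist}) on $\eta$, and restores all counters. It rotates by $\theta$ a neighbourhood of each of the $(b+1)^J$ distinct points
\begin{equation}\label{eq:Centres}
\eta=\sum_{j=1}^Jd_j\alpha^j,\qquad d_j\in\{0,\ldots,b\}.
\end{equation}

On these runs the number of instructions, the values of the counters, and $|\eta|$ are all at most $N^{C_1}$, for some constant $C_1$ and all large $N$. Given a good scale $\delta$, we choose
$$
N=\lfloor\delta^{-1/(3C_1)}\rfloor .
$$
For small $\delta$ the runs are legal. By proposition \ref{prop:Machine}, a fixed routine reproduces them in fewer than $\delta^{-3}-1$ steps. It has only scratch bits, hence one entrance and one exit. We map the exit sheet identically to the entrance sheet, which preserves injectivity. Through (\ref{eq:Code}) and (\ref{eq:xi}), the points (\ref{eq:Centres}) become periodic points of period at most $\delta^{-3}$, and near each of them the return map is the rotation by $\theta$.

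\subsection{Completion to a map of a square}

We carry out this construction for both signs $\epsilon$, and take the disjoint union. All the periodic orbits just described, for all $\delta$, are uniformly bounded. Replace each sheet by a large open rational square containing the points of these orbits, and restrict the map accordingly. Translate the squares by rational vectors to disjoint positions inside a rational square $\Omega$. We obtain a piecewise isometric bijection between two polygons $U,V\subset\Omega$, defined over $F$, with rotation angles $0$ and $\pm\theta$.

The complements of $U$ and $V$ in $\Omega$ have equal area. By the theorem of Hadwiger and Glur \cite{HadwigerGlur}, one can be dissected and reassembled into the other by translations and half-turns. This can be done over $F$. Indeed, one cut and a half-turn convert a triangle into a parallelogram, and a shear of a parallelogram along a side is effected by cuts and translations. Shears generate $\mathrm{SL}_2(F)$, so each triangle of a triangulation can be converted into a rectangle of unit width, and these rectangles can be stacked. Extending our map in this way, we obtain an invertible PWI $T$ of $\Omega$ of the kind required.

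\subsection{Conclusion of the proof}

For every sufficiently small good scale $\delta$, and $n=\lfloor\delta^{-3}\rfloor$, we have shown that
$$
\nu(n)\geqslant(b+1)^J,\qquad N\geqslant n^c .
$$
In case (a) the right side of the first inequality is $(N+1)^{\lfloor\log_2N\rfloor}$, which gives $i)$. In case (b) it is $2^N$, and $\theta$ is Diophantine. By (\ref{eq:Dense}), every large $n$ then lies between $\delta^{-3}$ and $\delta^{-C}$ for some good scale $\delta$. Since $\nu$ is non-decreasing, this gives $ii)$, and hence also $i)$ in this case.
\EndProof

%--------------------------------------------------------------------
\section{Proof of Theorem 2}\label{section:ProofUpper}

We follow the cells in blocks of $m$ steps. A cell can break into many pieces during a block only if many parallel cuts cross it. The distances between parallel cuts may be arbitrarily small, but they occupy few orders of magnitude, and each order of magnitude can be exploited only a few times along an orbit.

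\subsection{Scales of offsets}

A \textit{dyadic interval} is an interval $[2^i,2^{i+1})$, with $i\in\Z$.

\begin{lemma}\label{lemma:Scales}
Let $t_1,\ldots,t_M\in\R$ and $H\geqslant1$. The numbers $\sum k_lt_l$, with integers $|k_l|\leqslant H$, meet at most $CM\log(2MH)$ dyadic intervals. The constant $C$ is absolute.
\end{lemma}

\Proof
If they meet $2k$ dyadic intervals, we can select $k$ positive values, each more than twice the next. Their $2^k$ subset sums are distinct, and have coefficients of modulus at most $kH$. Hence $2^k\leqslant(2kH+1)^M$, and the bound follows.
\EndProof

Let $G_m$ be the set of products of at most $m$ factors $\zeta_a^{\pm1}$. It has $O(m^r)$ elements. The edges of the atoms lie on finitely many lines $\ell$, with equations $\re(\bar u_\ell z)=b_\ell$, $|u_\ell|=1$. Let $\mathcal L_m$ consist of all lines $g^{-1}\ell$, where $g$ is any composition of fewer than $m$ of the maps $g_a$. If an open convex set meets $\Omega$ but no line of $\mathcal L_m$, then it lies in a single $m$-cell.

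Write $g(z)=\rho z+\tau$. Then $\rho\in G_m$, and $\tau$ is a sum of at most $m$ terms $\rho'\tau_a$ with $\rho'\in G_m$. The line $g^{-1}\ell$ has unit normal $\bar\rho u_\ell$ and \textit{offset} $b_\ell-\re(\bar u_\ell\tau)$. Let $\mathcal O_m$ be the set of these offsets and their negatives, and put
$$
\mathcal U_m=\{\pm\rho u_\ell:\ \rho\in G_m,\ \ell\mbox{ an edge line}\}.
$$
The offsets are integer combinations, with coefficients of modulus at most $m$, of the $O(m^r)$ numbers $b_\ell$ and $\re(\bar u_\ell\rho'\tau_a)$.

If $r=0$, it follows that $\mathcal L_n$ has polynomially many lines. They divide the plane into polynomially many regions, and $i)$ is proved. From now on $r\geqslant1$ and $2\leqslant m\leqslant n$.

Let $\Sigma$ be the set of integers $i$ for which $[2^i,2^{i+1})$ contains a difference of two elements of $\mathcal O_m$. By lemma \ref{lemma:Scales},
\begin{equation}\label{eq:Sigma}
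|\Sigma|\leqslant Cm^r\log m .
\end{equation}

\begin{lemma}\label{lemma:Gaps}
Suppose that a subset of $\mathcal O_m$ has diameter at most $w$, and that its points are at least $d>0$ apart. Then it has at most $2^{j+1}$ elements, where $j$ is the number of $i\in\Sigma$ with $d<2^i\leqslant w$.
\end{lemma}

\Proof
Consider a subset of $\mathcal O_m$ of diameter less than $2^{i+1}$. If $i\notin\Sigma$, its diameter is less than $2^i$. If $i\in\Sigma$, it is the union of two sets of diameter less than $2^i$. Apply this repeatedly, from the largest $i$ with $2^i\leqslant w$ down to the largest $i$ with $2^i\leqslant d$. The number of sets is doubled at most $j+1$ times, and the final sets have at most one point.
\EndProof

\subsection{A tree of convex pieces}

For a convex polygon $X$ and $u\in\C$, let $w_u(X)$ be the length of the interval $\{\re(\bar uz):z\in X\}$. As a function of $u$, it is a norm. Any convex polygon $X'$ can be cut into at most $C_0$ convex polygons $X''$ with
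\begin{equation}\label{eq:Shrink}
w_u(X'')\leqslant\tfrac14w_u(X')\qquad\mbox{for all }u,
\end{equation}
where $C_0$ is absolute. Indeed this assertion is affinely invariant, so by John's theorem we may assume that $X'$ lies between discs of radii $1$ and $2$, and use a grid of squares of diameter $1/2$.

We construct a tree of convex polygons, whose root contains $\Omega$. A vertex $X$ at depth $k\geqslant1$ will lie in a single $km$-cell, so that $T^{km}$ acts on it as an isometry $h$. For the root we let $h$ be the identity. Cut $X$ along the lines of $h^{-1}\mathcal L_m$, and call the resulting polygons $X'$ which meet $\Omega$ the \textit{fragments} of $X$. The children of $X$ are obtained by cutting each fragment according to (\ref{eq:Shrink}). With $k_0=\lceil n/m\rceil$, the complexity $p(n)$ is at most the number of vertices at depth $k_0$. Up to that depth, all the lines of $h^{-1}\mathcal L_m$ have normals in $\mathcal U_{2n}$.

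We say that a fragment $X'$ of $X$ \textit{uses} $i\in\Sigma$ if
\begin{equation}\label{eq:Uses}
w_u(X')<2^i\leqslant w_u(X)\qquad\mbox{for some }u\in\mathcal U_{2n}.
\end{equation}
The \textit{index} of $X'$ is the number of elements of $\Sigma$ which it uses.

\begin{lemma}\label{lemma:Fragments}
A vertex $X$ of depth less than $k_0$ has at most $Cm^{2r}4^j$ fragments of index $j$.
\end{lemma}

\Proof
The lines of $h^{-1}\mathcal L_m$ have $O(m^r)$ directions. Those with a given normal $u$ which meet $X$ divide it into at most two outer slabs, and some inner slabs. Suppose that an inner slab of width $d$ contains a fragment $X'$ of index $j$. Since $w_u(X')\leqslant d$, at most $j$ elements $i\in\Sigma$ satisfy $d<2^i\leqslant w_u(X)$.

Take the least width $d$ among such slabs. After applying $h$, the offsets of their lower boundaries belong to $\mathcal O_m$, are at least $d$ apart, and span at most $w_u(X)$. By lemma \ref{lemma:Gaps} there are at most $2^{j+1}$ such slabs.

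So, over all directions, the slabs which contain fragments of index $j$ are bounded by $O(m^r2^j)$ lines. A fragment is determined by its slab in each direction. Distinct fragments of index $j$ therefore lie in distinct regions of the arrangement of these lines, and there are $O(m^{2r}4^j)$ regions.
\EndProof

\begin{lemma}\label{lemma:Uses}
Along a branch from the root to depth $k_0$, each $i\in\Sigma$ is used at most $C\log n$ times.
\end{lemma}

\Proof
Let $X_1\supset X_2\supset\cdots\supset X_L$ be the vertices at which the branch passes to a fragment using $i$, and let $u_1,\ldots,u_L$ be corresponding normals. By (\ref{eq:Shrink}) and (\ref{eq:Uses}),
\begin{equation}\label{eq:Widths}
w_{u_l}(X_l)\geqslant2^i,\qquad w_{u_k}(X_l)<2^i/4\quad(k<l).
\end{equation}
Put $\Delta_l=\max_{k,k'\leqslant l}|\det(u_k,u_{k'})|$. By (\ref{eq:Widths}) we have $u_2\neq\pm u_1$, so $\Delta_2>0$. For $l\geqslant3$, express $u_l$ in a basis $u_k,u_{k'}$ which realizes $\Delta_{l-1}$. Both coefficients have modulus at most $\Delta_l/\Delta_{l-1}$. The triangle inequality for the norm $w_u(X_l)$, together with (\ref{eq:Widths}), gives $\Delta_l>2\Delta_{l-1}$.

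Each $\Delta_l$ equals $\sin\phi$ for some $\phi\in(0,\pi/2]$. This $\phi$ is an integer combination, with coefficients $O(n)$, of $\pi$ and the arguments of the $\zeta_a$ and the $u_\ell$. By lemma \ref{lemma:Scales} such angles meet $O(\log n)$ dyadic intervals. Since $\phi/2<\sin\phi\leqslant\phi$, so do their sines. Hence $L=O(\log n)$.
\EndProof

\subsection{Conclusion of the proof}

By lemma \ref{lemma:Uses}, the indices along a branch have sum at most $S=\lceil C|\Sigma|\log n\rceil$. There are at most $2^{S+k_0}$ sequences of $k_0$ non-negative integers with sum at most $S$. By lemma \ref{lemma:Fragments}, each is realized by at most $(Cm^{2r})^{k_0}4^S$ branches. Therefore
\begin{equation}\label{eq:Master}
\log p(n)\leqslant C\Bigl(|\Sigma|+\frac nm\Bigr)\log n .
\end{equation}
Inserting (\ref{eq:Sigma}), with $m=\lceil n^{1/(r+1)}\rceil$, we obtain $ii)$.

If $T$ is defined over a number field, then all differences of offsets lie in a fixed number field. They have denominators at most $C^m$, and conjugates of modulus at most $C^m$. Taking norms, we see that a non-zero difference has modulus between $C^{-m}$ and $C^m$, for a larger $C$. Hence $|\Sigma|=O(m)$, and (\ref{eq:Master}) with $m=\lceil n^{1/2}\rceil$ gives $iii)$.
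\EndProof

%--------------------------------------------------------------------
\section{Proof of Theorem 3}\label{section:ProofRhombus}

The Transfer Lemma requires parallel cuts at widely separated times. When all atoms turn by the same Diophantine angle such cuts do not occur, and the cells cannot be very thin.

Cutting the atoms along the lines which contain their edges preserves the hypotheses and does not decrease $p(n)$. So we may assume that the atoms are convex. An $n$-cell $X$ is then a convex polygon with $O(n)$ edges. Each edge lies on a line $h_k^{-1}\ell$, where $\ell$ contains an edge of an atom, $k<n$, and $h_k$ is the isometry by which $T^k$ acts on $X$.

Modulo $\pi$, the angle between $h_k^{-1}\ell$ and $h_{k'}^{-1}\ell'$ is $(k-k'+l)\theta$, where the integer $l$ is bounded. If these lines are not parallel, they meet at an angle of at least $n^{-C}$, for $n\geqslant2$. If they are parallel, then $|k-k'|$ is bounded. In that case $h_{k'}h_k^{-1}$ belongs to a fixed finite set, so the lines either coincide or are at least $c$ apart.

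Let $X$ have diameter $d$. Place a diameter horizontally, and let $t$ be the vertical extent of $X$; the area of $X$ is at least $dt/2$. The upper and the lower boundary each contain an edge of horizontal extent at least $cd/n$, hence of slope $O(nt/d)$. If these two edges are not parallel, then $t/d\geqslant n^{-C}$. If they are parallel, they lie on distinct lines at distance $O(nt)$, so $t\geqslant c/n$, while $d$ is bounded. In both cases
\begin{equation}\label{eq:Fat}
\operatorname{area}X\geqslant n^{-C}(\operatorname{diam}X)^2 .
\end{equation}

Now $p(2n)$ is the number of pairs of $n$-cells $X,Y$ such that $T^nX$ meets $Y$. The sets $Y$ are disjoint. So are the sets $T^nX$, by invertibility. Both families satisfy (\ref{eq:Fat}). We charge each intersecting pair to a member of smaller diameter, and apply a packing argument which is standard for fat convex sets.

Let $Z$ be a set of either family, with diameter $d$. Let $Z'$ be a set of the other family which meets $Z$ and has diameter at least $d$. Contract $Z'$ towards a point of $Z\cap Z'$ until its diameter is $d$. The result lies in $Z'$, has area at least $n^{-C}d^2$, and is contained in a disc of radius $2d$ which depends only on $Z$. Thus at most $4\pi n^C$ pairs are charged to $Z$, and
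$$
p(2n)\leqslant8\pi n^Cp(n).
$$
Iterating, we get $\log p(2^k)=O(k^2)$. The theorem follows because $p$ is non-decreasing.
\EndProof

%--------------------------------------------------------------------
\section{Polyhedral billiards}\label{section:Billiards}

We conclude by proving corollary \ref{cor:Billiard}. The routing of beams by flat mirrors is a standard device; see \cite{ReifTygarYoshida}. Let $T$ be given by theorem \ref{thm:Lower}, statement $ii)$, and regard $\Omega$ as lying in the horizontal plane of $\R^3$.

For each atom $P_a$ in turn, we write $g_a=\rho_4\rho_3\rho_2\rho_1$ as a product of four reflections in lines. Choose $\rho_1$ with a distant axis. Choose $\rho_4$ with a much more distant axis, in the direction which makes $\rho_4g_a\rho_1$ a translation. Write this translation as $\rho_3\rho_2$, with parallel axes which are more distant still. In this way we can arrange that the polygons
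$$
\rho_1P_a,\qquad\rho_2\rho_1P_a,\qquad\rho_3\rho_2\rho_1P_a,
$$
over all $a$, have closures disjoint from each other and from $\overline\Omega$. Moreover each reflection $\rho$ is applied to a polygon $P$ whose closure lies strictly on one side of its axis $\ell$.

Over $P\cup\rho P$, consider the two mirrors at height $h-\operatorname{dist}(z,\ell)$. They turn a vertical ray ascending over $z\in P$ into a horizontal ray, and then into a vertical ray descending over $\rho z$. We use such a roof for each $\rho_1$ and $\rho_3$, at positive heights. For each $\rho_2$ and $\rho_4$ we use an inverted roof, at negative heights. Thicken each mirror vertically, away from the horizontal plane, to make it a polyhedral obstacle. Choose the heights so that different roofs occupy disjoint ranges of height, and enclose everything in a cube.

A horizontal ray meets only the roof which produced it. A vertical line which avoids the boundaries of our polygons meets at most one upper and one lower obstacle. Hence a ray which leaves $z\in P_a$ vertically upwards makes eight reflections, and then ascends through $Tz$. The first face which it hits determines $a$. An elliptic point of period $k$ therefore yields a periodic trajectory with $8k$ reflections. Distinct elliptic points with the same period lie in distinct cells, so they yield distinct sequences of faces. There are thus at least $\nu(\lfloor n/8\rfloor)$ such sequences of length at most $n$, and the corollary follows.
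\EndProof

%--------------------------------------------------------------------
\begin{thebibliography}{99}
\small

\bibitem{AdlerKitchensTresser}
R. Adler, B. Kitchens and C. Tresser, Dynamics of non-ergodic piecewise affine maps of the torus, {\it Ergodic Theory Dynam. Systems} {\bf 21} (2001) 959--999.

\bibitem{Ashwin}
P. Ashwin, Elliptic behaviour in the sawtooth standard map, {\it Phys. Lett. A} {\bf 232} (1997) 409--416.

\bibitem{Baker}
A. Baker, {\it Transcendental Number Theory}, Cambridge University Press (1975).

\bibitem{BarringtonImmermanStraubing}
D. A. M. Barrington, N. Immerman and H. Straubing, On uniformity within $NC^1$, {\it J. Comput. System Sci.} {\bf 41} (1990)274--306.

\bibitem{BedarideCassaigne}
N. B\'edaride and J. Cassaigne, Outer billiard outside regular polygons, {\it J. London Math. Soc.} {\bf 84} (2011) 303--324.

\bibitem{Bennett}
C. H. Bennett, Logical reversibility of computation, {\it IBM J. Res. Develop.} {\bf 17} (1973) 525--532.

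\bibitem{BoshernitzanCarroll}
M. D. Boshernitzan and C. R. Carroll, An extension of Lagrange's theorem to interval exchange transformations over quadratic fields, {\it J. Anal. Math.} {\bf 72} (1997) 21--44.

\bibitem{Buzzi}
J. Buzzi, Piecewise isometries have zero topological entropy, {\it Ergodic Theory Dynam. Systems} {\bf 21} (2001) 1371--1377.

\bibitem{CockramAshwinRodrigues}
N. Cockram, P. Ashwin and A. Rodrigues, Renormalization of translated cone exchange transformations, arXiv:2312.17405.

\bibitem{Goetz}
A. Goetz, Dynamics of piecewise isometries, {\it Illinois J. Math.} {\bf 44} (2000) 465--478.

\bibitem{GutkinHaydn}
E. Gutkin and N. Haydn, Topological entropy of polygon exchange transformations and polygonal billiards, {\it Ergodic Theory Dynam. Systems} {\bf 17} (1997) 849--867.

\bibitem{HadwigerGlur}
H. Hadwiger and P. Glur, Zerlegungsgleichheit ebener Polygone, {\it Elem. Math.} {\bf 6} (1951) 97--106.

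\bibitem{HesseAllenderBarrington}
W. Hesse, E. Allender and D. A. M. Barrington, Uniform constant-depth threshold circuits for division and iterated multiplication, {\it J. Comput. System Sci.} {\bf 65} (2002) 695--716.

\bibitem{Hooper}
W. P. Hooper, Renormalization of polygon exchange maps arising from corner percolation, {\it Invent. Math.} {\bf 191} (2013) 255--320.

\bibitem{Immerman}
N. Immerman, {\it Descriptive Complexity}, Springer (1999).

\bibitem{Katok}
A. Katok, The growth rate for the number of singular and periodic orbits for a polygonal billiard, {\it Comm. Math. Phys.} {\bf 111} (1987) 151--160.

\bibitem{KouptsovLowensteinVivaldi}
K. L. Kouptsov, J. H. Lowenstein and F. Vivaldi, Quadratic rational rotations of the torus and dual lattice maps, {\it Nonlinearity} {\bf 15} (2002) 1795--1842.

\bibitem{LowensteinVivaldi}
J. H. Lowenstein and F. Vivaldi, Renormalization of a one-parameter family of piecewise isometries, arXiv:1406.6910.

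\bibitem{Moore}
C. Moore, Generalized shifts: unpredictability and undecidability in dynamical systems, {\it Nonlinearity} {\bf 4} (1991) 199--230.

\bibitem{ReifTygarYoshida}
J. H. Reif, J. D. Tygar and A. Yoshida, Computability and complexity of ray tracing, {\it Discrete Comput. Geom.} {\bf 11} (1994) 265--288.

\bibitem{Scheglov}
D. Scheglov, Growth of periodic orbits and generalized diagonals for typical triangular billiards, {\it J. Mod. Dyn.} {\bf 7} (2013) 31--44.

\bibitem{Schwartz}
R. E. Schwartz, {\it The Octagonal PETs}, American Mathematical Society (2014).

\bibitem{YokoyamaAxelsenGluck}
T. Yokoyama, H. B. Axelsen and R. Gl\"uck, Fundamentals of reversible flowchart languages, {\it Theoret. Comput. Sci.} {\bf 611} (2016) 87--115.

\end{thebibliography}

\end{document}
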